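# On the Kodaira dimension of orbit closures of Abelian differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the birational geometry of projectivized $\mathrm{GL}_2^+(\mathbb R)$-orbit closures in a stratum of Abelian differentials with labeled zeros. Among the orbit closures that do not consist of torus covers, all but finitely many dominate a curve or a surface of general type, so only finitely many are unirational. Outside dimensions three and four, all but finitely many are themselves of general type. In those two dimensions we give an exact criterion, and in dimension three we exhibit infinitely many uniruled examples. The proofs use no classification of orbit closures.

## 1. Introduction

Let $\mathcal H(\mu)$ be the stratum of Abelian differentials $(X,\omega)$ of genus $g$ with labeled zeros $z_1,\dots,z_n$ of positive orders $\mu=(m_1,\dots,m_n)$. By Eskin–Mirzakhani–Mohammadi and Filip ([EM], [EMM], [Fi1]), the closure $\mathcal M$ of any $\mathrm{GL}_2^+(\mathbb R)$-orbit is an algebraic variety. We write $\mathbb P\mathcal M$ for its image in the coarse moduli space of the projectivized stratum, so that $\dim\mathbb P\mathcal M=\dim\mathcal M-1$.

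Every stratum contains infinitely many of these varieties, and it is natural to ask for their Kodaira dimension. Answers are available for special series.

- In genus two, the eigenform loci are birational to Hilbert modular surfaces [Mc1]. For maximal orders, all but finitely many of these surfaces are of general type ([HZ], [vdG]).
- The genus of the Weierstrass and Prym–Teichmüller curves tends to infinity ([Mu], [TZ]). See [JM] for further series of arithmetic Teichmüller curves.
- Many strata of large genus are of general type ([CCM], [BCM]).

The results on series of orbit closures rest on explicit counts of cusps and orbifold points. For a general orbit closure there is a formula for the canonical class [CMS], but such counts are not available. Our main result does not need them.

**Theorem 1.1.** *Fix $\mu$, and consider the orbit closures $\mathcal M\subset\mathcal H(\mu)$ that do not consist of torus covers and have $\dim\mathcal M\notin\{3,4\}$. For all but finitely many of them, $\mathbb P\mathcal M$ is of general type.*

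For instance, McMullen's Prym eigenform loci [Mc2] in the principal strata of genus four and five have dimension five and six. Hence all their components are of general type once the non-square discriminant is large.

By Eskin–Filip–Wright [EFW], all but finitely many orbit closures that do not consist of torus covers have rank one and a real quadratic field of definition. Such an orbit closure has a period map $\pi$ to a Hilbert modular surface. We denote the closure of its image by $Y_{\mathcal M}$. It is a curve or the whole surface. Theorem 1.1 follows from separate statements about the base and the fibers of $\pi$.

**Theorem 1.2.** *Fix $\mu$. For all but finitely many orbit closures $\mathcal M\subset\mathcal H(\mu)$ that do not consist of torus covers, $Y_{\mathcal M}$ is of general type. In particular, $\mathbb P\mathcal M$ is unirational or rationally connected for only finitely many of them.*

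This also holds for unlabeled zeros, since $\pi$ does not involve the labels. The statement about the fibers has no finite set of exceptions and holds for fields of any degree.

**Theorem 1.3.** *Let $\mathcal M$ be a non-arithmetic orbit closure of rank one, in any genus. Let $F$ be a component of a very general fiber of $\pi\colon\mathbb P\mathcal M\to Y_{\mathcal M}$. If $\dim F\ge 2$, then $F$ is of general type.*

One-dimensional fibers account for the dimensions excluded in Theorem 1.1.

**Theorem 1.4.** *Fix $\mu$. For all but finitely many orbit closures $\mathcal M\subset\mathcal H(\mu)$ that do not consist of torus covers, $\mathbb P\mathcal M$ fails to be of general type if and only if the general fiber of $\pi$ is a union of curves of geometric genus at most one. This happens for infinitely many non-arithmetic orbit closures of dimension three in $\mathcal H(2,2,1,1)$.*

We do not determine the Kodaira dimension of loci of torus covers. They must be excluded from Theorem 1.1, as Example 6.2 shows. We also leave open whether dimension four contributes infinitely many exceptions. The finiteness statements are ineffective, because they use equidistribution.

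The proof of Theorem 1.3 in Section 3 maps a fiber to a power of an abelian variety by means of the zeros. The proof of Theorem 1.2 occupies Sections 4 and 5. There we absorb non-canonical singularities by making pluricanonical forms vanish along the boundary, a device used for instance in [Ta] and [CCM, Proposition 1.3]. Deducing finiteness from equidistribution goes back to [MW] and [EFW], and the use of thin parts of small relative volume follows [ABB+].

## 2. From orbit closures to Hilbert modular varieties

In this section we collect the structure theory that we need and determine the endomorphisms at a very general point.

### 2.1. The period map

In period coordinates, each branch of an orbit closure $\mathcal M$ is a linear subspace $T\mathcal M\subset H^1(X,\{z_j\};\mathbb C)$ defined over $\mathbb R$. Let $p$ be the projection to absolute cohomology. The *rank* of $\mathcal M$ is $\frac12\dim p(T\mathcal M)$. The field of definition $k$ of $T\mathcal M$ is a totally real number field, and its degree $e$ is the *degree* of $\mathcal M$. We call $\mathcal M$ *non-arithmetic* if $e\geq 2$. The orbit closures of rank one and degree one are exactly the loci of torus covers.

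Suppose that $\mathcal M$ has rank one. Then $p(T\mathcal M)$ is the complexification of the tautological plane
$$P=\langle \operatorname{Re}\omega,\operatorname{Im}\omega\rangle\subset H^1(X;\mathbb R).$$
By [Wr] and [Fi2], the Galois conjugates $H_1=P,H_2,\dots,H_e$ are mutually orthogonal subvariations of Hodge structure. Their direct sum $H$ is defined over $\mathbb Q$. The field $k$ acts on $H_{\mathbb Q}$ by self-adjoint endomorphisms, and it acts on $H_j$ through its $j$-th embedding.

Put $\Lambda=H\cap H^1(X;\mathbb Z)$. This lattice is the first cohomology of a quotient $A$ of the Jacobian of $X$. The abelian variety $A$ has dimension $e$, and $\omega$ is the pullback of an eigenform $\omega_A$ for the action of $k$.

Let $\Gamma_\Lambda\subset\mathrm{PSL}_2(k)$ be the stabilizer of $\Lambda\subset H_{\mathbb Q}\cong k^2$. The Hodge structures on the $H_j$ define an algebraic map
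$$\pi\colon\mathbb P\mathcal M\longrightarrow X_\Lambda=\Gamma_\Lambda\backslash\mathbb H^e ,$$
and $Y_{\mathcal M}$ is the closure of its image in $X_\Lambda$. The first coordinate parametrizes each Teichmüller disc. Thus each disc is mapped onto the graph of a holomorphic map $\mathbb H\to\mathbb H^{e-1}$.

### 2.2. Finiteness and equidistribution

The unit area locus of $\mathcal M$ carries an ergodic $\mathrm{SL}_2(\mathbb R)$-invariant probability measure $\nu_{\mathcal M}$ in the Lebesgue class. We use the following two theorems.

**Theorem 2.1** ([EMM, Theorem 2.3 and Corollary 2.5]). *Every sequence of orbit closures $\mathcal M_i$ in a stratum has a subsequence for which $\nu_{\mathcal M_i}$ converges weakly to $\nu_{\mathcal N}$, where $\mathcal N$ is an orbit closure containing all terms of the subsequence.*

**Theorem 2.2** ([EFW, Theorem 1.5]). *In each stratum, all but finitely many orbit closures have rank one and degree at most two. All but finitely many of those of rank one and degree two have codimension two in one of finitely many orbit closures of rank two and degree one.*

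### 2.3. Endomorphisms

**Lemma 2.3.** *Let $\mathcal M$ have rank one. For a very general point of $Y_{\mathcal M}$, we have $\operatorname{End}(A)\otimes\mathbb Q=k$.*

*Proof.* The points with more endomorphisms form a countable union of subvarieties of $X_\Lambda$. So it suffices to find one point of $\mathcal M$ with the stated property. Choose a smooth point at which every rational endomorphism $T$ of the Hodge structure $H$ remains a Hodge endomorphism under parallel transport. This excludes only countably many proper analytic subsets.

Up to a constant, the derivative of the Hodge structure along the Teichmüller flow is the symmetric form
$$B(\alpha,\beta)=\frac i2\int_X\alpha\beta\,\frac{\bar\omega}{\omega}$$
on $H^{1,0}(X)$, see [Fo, Section 2]. Write $B(\alpha,\beta)=(\alpha,C\beta)$ for the Hodge inner product, where $C$ is antilinear. Since $T$ is real, flat and of type $(0,0)$, it commutes with $C$ on $H^{1,0}$.

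By Cauchy–Schwarz, $|B(\alpha,\beta)|\le\|\alpha\|\,\|\beta\|$. For nonzero forms, equality forces $\alpha/\omega$ to be a multiple of the complex conjugate of $\beta/\omega$, so both are constant. Hence the top eigenspace of $C^2$ is $\mathbb C\omega$, and $T$ preserves this line.

The same holds at all nearby points. So $T$ preserves an open set of lines in $H_1\otimes\mathbb C$, and it acts on $H_1$ as a scalar. This scalar lies in $k$. As $T$ is rational, it acts on the other $H_j$ by the conjugate scalars. Thus $T\in k$. ∎

## 3. The fibers of the period map

The purpose of this section is to prove Theorem 1.3. A point of $X_\Lambda$ determines $A$ only up to the automorphism $-1$, so we need a variant of Ueno's theorem for Kummer varieties.

**Lemma 3.1.** *Let $Z$ be an irreducible subvariety of dimension $d\ge2$ of an abelian variety, and suppose that only finitely many translations preserve $Z$. Then the image of $Z$ in the quotient by $\pm1$ is of general type.*

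*Proof.* Let $V$ be the space of restrictions to $Z$ of translation-invariant $d$-forms. The rational map defined by $V$ is the Gauss map of $Z$. It is generically finite because the stabilizer of $Z$ is finite [GH, Section 4]. If $-Z\ne Z$, the image is birational to $Z$ and we are done.

Suppose $-Z=Z$. For $\alpha,\beta\in V$, the bicanonical form $\alpha\beta$ is invariant, so it descends to a rational form $\eta$ on $Z/\pm1$. It suffices to show that $\eta$ is regular along every divisorial valuation $w$ of the quotient. Let $v$ be a divisorial valuation of $\mathbb C(Z)$ above $w$. If $v$ is unramified, there is nothing to prove.

If $v$ is ramified, its center on $Z$ is pointwise fixed by $-1$, so it is a two-torsion point. The forms in $V$ are linear combinations of forms $df_1\wedge\dots\wedge df_d$, where the $f_j$ are linear coordinates vanishing at that point. Hence they vanish along $v$ to order at least $d-1\ge1$. Therefore
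$$2\operatorname{ord}_w\eta+2=\operatorname{ord}_v(\alpha\beta)\ge2 ,$$
and $\operatorname{ord}_w\eta\ge 0$. ∎

*Proof of Theorem 1.3.* Let $A$ be the abelian variety that corresponds to the chosen point of $Y_{\mathcal M}$. By Lemma 2.3, its only polarized automorphisms are $\pm1$. Each point of $F$ therefore determines a quotient map $\varphi\colon\operatorname{Jac}(X)\to A$ up to sign. Since the zeros are labeled, the formula
$$u=\bigl(\varphi(z_2-z_1),\dots,\varphi(z_n-z_1)\bigr)$$
defines a rational map $F\dashrightarrow A^{n-1}/\pm1$. Let $Z\subset A^{n-1}$ be a component of the preimage of the closure of its image.

Work in an orbifold chart near a general point of $F$. Choose $\varphi$ continuously and normalize $\omega=\varphi^*\omega_A$. The absolute periods of $\omega$ are then constant. The linear map
$$\ell=(\omega_A,\dots,\omega_A)\colon\operatorname{Lie}(A^{n-1})\longrightarrow\mathbb C^{n-1}$$
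sends $du$ to the differentials of the relative periods $\int_{z_1}^{z_j}\omega$. Absolute and relative periods together are local coordinates on the stratum, so $\ell\circ du$ is injective. Consequently $\dim Z=\dim F$, and $\ell$ is injective on the general tangent space of $Z$.

Suppose that a nonzero abelian subvariety $A'\subset A^{n-1}$ preserves $Z$. Then $\operatorname{Lie}(A')$ is contained in every tangent space of $Z$, so $\ell$ is injective on it. By Poincaré reducibility there is a nonzero homomorphism
$$T=(T_2,\dots,T_n)\colon A\longrightarrow A'\subset A^{n-1}.$$
By Lemma 2.3, each $T_j$ lies in $k$. Hence $dT$ is injective, and so is $\ell\circ dT$. On the other hand, every $T_j^*\omega_A$ is a multiple of $\omega_A$, so $\ell\circ dT$ has rank one. This contradicts $\dim A=e\ge2$.

Thus $Z$ has finite stabilizer. By Lemma 3.1, $F$ admits a dominant generically finite map to a variety of general type. ∎

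## 4. Singularities of congruence covers

The Hilbert modular surfaces $X_\Lambda$ may belong to non-maximal orders. We therefore supplement the classical result for maximal orders with a statement about covers.

**Theorem 4.1** ([HZ], [vdG, Chapter VII]). *Let $k$ range over real quadratic fields and $\mathfrak a$ over their narrow ideal classes. Only finitely many of the surfaces $\mathrm{PSL}(\mathcal O_k\oplus\mathfrak a)\backslash\mathbb H^2$ are not of general type.*

**Proposition 4.2.** *Fix $\Gamma_0=\mathrm{PSL}(\mathcal O_k\oplus\mathfrak a)$, and let $\Gamma_i\subset\Gamma_0$ be congruence subgroups of index $n_i\to\infty$. Then $\Gamma_i\backslash\mathbb H^2$ is of general type for large $i$.*

*Proof.* By a theorem of Levit [Le], the quotients of $\mathbb H^2$ by pairwise non-conjugate irreducible congruence lattices converge to $\mathbb H^2$ in the sense of Benjamini–Schramm. This means that for each $R$, the points moved by at most $R$ by some nontrivial element have relative volume tending to zero. Apply this to the preimages of a fixed small ball in $\Gamma_0\backslash\mathbb H^2$. We obtain
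$$\#\operatorname{Fix}(\gamma,\Gamma_0/\Gamma_i)=o(n_i)\qquad\text{for every fixed }\gamma\ne1.\tag{1}$$

*Step 1: vanishing along the exceptional divisor.* Let $X^*$ be the Baily–Borel compactification of $\Gamma_0\backslash\mathbb H^2$. It is log canonical, and $K_{X^*}$ is ample. Let $r\colon W\to X^*$ be the standard resolution of the cusps and elliptic points, blown up at nodes if necessary so that the reduced exceptional divisor $D$ has simple normal crossings. Then $r^*K_{X^*}\le K_W+D$. Fix an effective $\mathbb Q$-divisor $E$ with support $D$ such that
$$L=r^*K_{X^*}-E$$
is ample.

Let $q\colon W_i\to W$ be the normalization of $W$ in the cover defined by $\Gamma_i$. For sufficiently divisible $l$, a section $s$ of $lq^*L$ is a rational $l$-canonical form that comes from a holomorphic form on $\mathbb H^2$.

Let $v$ be a divisorial valuation of the cover, lying above $w$ with ramification index $b$. Let $a(w)\in\mathbb Z_{\ge0}$ be the log discrepancy of $w$ for the pair $(W,D)$. Then
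$$\operatorname{ord}_v(s)\ \ge\ l\,\bigl(b\,a(w)+b\,w(E)-1\bigr).\tag{2}$$
So a pole has order at most $l$, and it requires $a(w)=0$ and $b\,w(E)<1$. The first condition says that $w$ is monomial in the components of $D$. The second then leaves finitely many $w$ and bounds $b$ by a constant $b_0$, both independently of $i$.

Blow up nodes of $D$ until these valuations are curves $E_1,\dots,E_m$ on $W$. We keep the notation $W$, $W_i$, $D$ and $L$ for the new objects. The class $L$ is now nef, with $L^2>0$.

*Step 2: few curves carry poles.* Let $\gamma_j\in\Gamma_0$ be the monodromy around $E_j$. The points of $W_i$ above a general point of $E_j$ correspond to the cycles of $\gamma_j$ on $\Gamma_0/\Gamma_i$. The ramification index $b$ is the length of the cycle.

If $E_j$ lies over a cusp, then $\gamma_j$ has infinite order. If $E_j$ lies over an elliptic point and $\gamma_j^b=1$, then the map from $W_i$ to $X^*$ lifts locally to $\mathbb H^2$, so $s$ is regular there.

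Hence poles occur only along curves $C\subset W_i$ above some $E_j$ for which $b\le b_0$ and $\gamma_j^b\ne1$. Call these curves *bad*, and write $\deg C$ for the degree of $C\to E_j$. By (1),
$$\sum_{C\text{ bad}}\deg C=o(n_i).\tag{3}$$

*Step 3: counting conditions.* The map $q$ is étale outside the normal crossing divisor $D$, so it is locally toric. In particular, distinct curves above the same $E_j$ are disjoint. It follows that $b\,C^2=E_j^2\deg C$. For $0\le t<l$ we therefore have
$$(lq^*L-tC)\cdot C\le c\,l\deg C ,$$
with a constant $c$ independent of $i$.

Consider the sections of $lq^*L$ vanishing to order at least $t$ along $C$, modulo those vanishing to order at least $t+1$. They embed into the sections of a line bundle on the normalization of $C$, whose degree is at most the intersection number above. Vanishing to order $l$ along $C$ thus imposes at most $c\,l^2\deg C+l$ conditions.

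By (2), a section that satisfies these conditions for all bad $C$ is regular on every smooth model $\widetilde W_i$. Riemann–Roch gives
$$h^0(\widetilde W_i,lK)\ \ge\ l^2\Bigl(\tfrac12\,n_iL^2-c\sum_{C\text{ bad}}\deg C\Bigr)-O_i(l).$$
By (3), the coefficient of $l^2$ is positive for large $i$. ∎

## 5. The image of the period map

We now prove Theorem 1.2. Suppose that it fails for infinitely many distinct orbit closures $\mathcal M_i$. We pass to subsequences freely.

By Theorem 2.2, we may assume that the $\mathcal M_i$ have rank one and degree two, and that they have codimension two in a fixed $\mathcal N_0$ of rank two and degree one. By Theorem 2.1, the measures $\nu_i=\nu_{\mathcal M_i}$ converge to $\nu_{\mathcal N}$, where $\mathcal M_i\subset\mathcal N\subset\mathcal N_0$.

If $\mathcal N$ had rank one, it would have codimension at least two in $\mathcal N_0$, and so it would equal every $\mathcal M_i$. Hence $\mathcal N$ has rank two, and $p(T\mathcal N)$ is four-dimensional and rational. At the points of $\mathcal M_i$ where $\mathcal N$ has a single branch, this space contains $P$ and its conjugate. It therefore coincides with the complexification of the space $H$ attached to $\mathcal M_i$. We write $H$ for its real points, and $\Lambda$ for its integral points, on all of the single-branch locus of $\mathcal N$.

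### 5.1. Endomorphisms of bounded norm

For $R>0$, let $Z_R$ be the set of unit area points of $\mathcal N$ at which one of the following holds:

- $\mathcal N$ has more than one branch;
- some non-scalar $T\in\operatorname{End}_{\mathbb Z}(\Lambda)$ preserves $P$ and has operator norm at most $R$ for the Hodge norm.

**Lemma 5.1.** *For every $R$ we have $\nu_i(Z_R)\to0$.*

*Proof.* The locus of multiple branches is closed and $\nu_{\mathcal N}$-null. Away from it, locally only finitely many $T$ satisfy the norm bound. Hence $Z_R$ is closed.

A non-scalar $T$ preserves only a proper subvariety of the Grassmannian of planes in $H$. In period coordinates on $\mathcal N$, the map to $(\operatorname{Re}\omega,\operatorname{Im}\omega)\in H\oplus H$ is linear and surjective. Hence $\nu_{\mathcal N}(Z_R)=0$. Weak convergence of probability measures now gives $\limsup\nu_i(Z_R)\le\nu_{\mathcal N}(Z_R)=0$. ∎

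### 5.2. Two-dimensional images

**Proposition 5.2.** *If all $Y_{\mathcal M_i}$ are surfaces, then infinitely many of them are of general type.*

*Proof.* Here $Y_{\mathcal M_i}=X_{\Lambda_i}$. The group $\Gamma_{\Lambda_i}$ is a congruence subgroup of the stabilizer of $\mathcal O_{k_i}\Lambda_i\cong\mathcal O_{k_i}\oplus\mathfrak a_i$. So $X_{\Lambda_i}$ covers one of the surfaces in Theorem 4.1.

A cover of a surface of general type is of general type. We may therefore assume that $k_i=k=\mathbb Q(\sqrt d)$, and that all $\Gamma_{\Lambda_i}$ lie in one group $\Gamma_0$. By Proposition 4.2, it suffices to show that their indices are unbounded.

If they were bounded, we could assume that $\Gamma_{\Lambda_i}$ is constant. The $\mathbb Z$-span of its preimage in $\mathrm{SL}_2(k)$ is a ring that preserves every $\Lambda_i$. Since the group contains lattices of upper and of lower unipotent matrices, this ring spans $M_2(k)$ over $\mathbb Q$. It thus contains $T=m\sqrt d\in k$ for some fixed integer $m\ge1$.

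The endomorphism $T$ acts on $H_1$ and $H_2$ by $\pm m\sqrt d$. So it is non-scalar on $H$, preserves $P$, and has norm $R=m\sqrt d$ at every point of $\mathcal M_i$. This gives $\nu_i(Z_R)=1$, which contradicts Lemma 5.1. ∎

### 5.3. One-dimensional images

**Proposition 5.3.** *If all $Y_{\mathcal M_i}$ are curves, then their geometric genus is at least two for large $i$.*

*Proof.* A Teichmüller disc in $\mathcal M_i$ maps onto the graph $\Delta\subset\mathbb H^2$ of a holomorphic map $f\colon\mathbb H\to\mathbb H$. This graph is an irreducible component of the preimage of $Y_{\mathcal M_i}$. Let $G_i\subset\Gamma_{\Lambda_i}$ be its stabilizer, acting on $\mathbb H$ through the first embedding.

The quotient $S_i=G_i\backslash\mathbb H$ is the normalization of $Y_{\mathcal M_i}$. It is an algebraic curve with finitely many orbifold points, so $G_i$ is a lattice.

The components of the preimage of $Y_{\mathcal M_i}$ are permuted transitively by $\Gamma_{\Lambda_i}$. So at each unit area point of $\mathcal M_i$ we can mark $\Lambda_i$ in such a way that the Teichmüller disc maps to $\Delta$. The basis $(\operatorname{Re}\omega,\operatorname{Im}\omega)$ of $H_1$ then defines a measurable equivariant map to $G_i\backslash\mathrm{PSL}_2(\mathbb R)$. By invariance, this map sends $\nu_i$ to Haar measure. Thus $\nu_i$ pushes forward to the normalized hyperbolic area on $S_i$.

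Fix $\varepsilon>0$ smaller than the Margulis constant of $\mathbb H$. Put
$$\rho(\tau)=\min_{\gamma\in G_i\setminus\{1\}}\operatorname{dist}(\tau,\gamma\tau),$$
and call $\{\rho<\varepsilon\}\subset S_i$ the thin part.

Suppose that $\gamma\neq1$ moves $\tau$ by less than $\varepsilon$. By the Schwarz–Pick lemma, its Galois conjugate moves $f(\tau)$ by less than $\varepsilon$ as well. A lift of $\gamma$ to $\mathrm{SL}_2(k_i)$ is then a non-scalar endomorphism of $\Lambda_i$ that preserves $P$ and has Hodge norm at most $e^{\varepsilon/2}$. Lemma 5.1 yields
$$\operatorname{area}\{\rho<\varepsilon\}=o(\operatorname{area}S_i).\tag{4}$$

Let $s_i$ be the total number of cusps and orbifold points of $S_i$. By the Margulis lemma, the group of a component of the thin part is cyclic or infinite dihedral. So each component accounts for at most two of these $s_i$ points.

A component that accounts for at least one of them contains a point with $\rho=3\varepsilon/4$. Since $\rho$ is $2$-Lipschitz, the disc of radius $\varepsilon/8$ around that point is embedded and lies in the component. Hence (4) gives $s_i=o(\operatorname{area}S_i)$. By Gauss–Bonnet, for large $i$,
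$$2g(S_i)-2\ \ge\ \frac{\operatorname{area}S_i}{2\pi}-s_i\ >\ 0 .\qquad ∎$$

*Proof of Theorem 1.2.* After passing to a subsequence, $\dim Y_{\mathcal M_i}$ is constant. Then Proposition 5.2 or Proposition 5.3 contradicts the choice of the $\mathcal M_i$. The last assertion follows because a rationally connected variety cannot dominate a positive-dimensional variety of general type. ∎

## 6. General type and the exceptions

It remains to combine the results on the base and on the fibers, and to give the examples.

*Proof of Theorems 1.1 and 1.4.* Discard the finitely many exceptions in Theorems 1.2 and 2.2. Take a smooth projective model of $\mathbb P\mathcal M$ on which $\pi$ is a morphism, and form the Stein factorization. Its base is generically finite over $Y_{\mathcal M}$, hence of general type. Let $F$ be its very general fiber.

Kollár's theorem [Ko] states that a fiber space whose general fiber is of general type has Kodaira dimension at least the dimension of the fiber plus the Kodaira dimension of the base. So $\mathbb P\mathcal M$ is of general type whenever $F$ is a point or is of general type. By Theorem 1.3, the only other possibility is that $F$ is a curve of genus at most one. In that case $\mathbb P\mathcal M$ is covered by such curves and is not of general type.

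Finally,
$$\dim F=\dim\mathcal M-1-\dim Y_{\mathcal M},\qquad \dim Y_{\mathcal M}\in\{1,2\}.$$
So $\dim F=1$ forces $\dim\mathcal M\in\{3,4\}$. The last assertion of Theorem 1.4 is Example 6.1. ∎

**Example 6.1.** There are infinitely many non-arithmetic Teichmüller curves in $\mathcal H(2)$ [Mc1]. Write a point of one of them as $y^2=h(x)$, with $h$ monic of degree five and $\omega=dx/y$. For general $t$, consider the double cover
$$X_t:\qquad y^2=h(x),\quad w^2=x-t .$$
It is branched at a pair of points exchanged by the hyperelliptic involution, and the pullback of $\omega$ lies in $\mathcal H(2,2,1,1)$. Letting the base point, the scale and $t$ vary, we obtain a non-arithmetic orbit closure $\mathcal M$ of dimension three.

The sign changes of $y$ and $w$ preserve the line spanned by $\omega$. They act transitively on the four labelings of the zeros. Hence $t\mapsto X_t$ defines a rational curve in a fiber of $\pi$, and $\mathbb P\mathcal M$ is uniruled.

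**Example 6.2.** For $g\ge4$, consider double covers of elliptic curves $E$ branched at $2g-2$ labeled points, where the first two points differ by a torsion point of exact order $N$. The components of these loci are orbit closures of dimension $2g-2\ge6$, and varying $N$ gives infinitely many of them.

Fix $E$ and the first two points. The remaining data are parametrized by an open subset of an étale cover of $E^{2g-4}$. So the projectivized orbit closures are covered by images of positive-dimensional abelian varieties, and none of them is of general type.
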